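\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\HH{\mathcal{H}}
\def\eps{\varepsilon}
\def\JD{\langle D\rangle}
\providecommand{\norm}[1]{\lVert #1\rVert}

\title[Scattering for supercritical equations]{Scattering for supercritical
wave and Klein--Gordon equations in 2 space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove scattering for large solutions of defocusing wave and Klein--Gordon
equations in the plane with nonlinearities far beyond the Trudinger--Moser
range. The potential may grow like $\exp(|u|^p)$ for any $p$, or even doubly
exponentially. The field may be real, complex or vector-valued, and the data
need no symmetry. The proof combines the flux of potential energy through
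light cones with the sign of the fundamental solution and a Morawetz estimate.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of solutions
$u:\RR\times\RR^2\to\RR^N$ of
\begin{equation}\label{eq:main}
 u_{tt}-\Delta u+m^2u+g(u)=0,\qquad m\in\{0,1\},
\end{equation}
where $g=\nabla G$ and $G(u)=\Phi(|u|)$. Real and complex fields correspond to
$N=1$ and $N=2$. We write $u[t]=(u(t),u_t(t))$ and prescribe
\begin{equation}\label{eq:data}
 u[0]=(u_0,u_1)\in\HH^s:=H^s(\RR^2)\times H^{s-1}(\RR^2),\qquad 1<s\le\tfrac32 .
\end{equation}
The conserved energy is
\[
 E=\int_{\RR^2}\Big(\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+F(u)\Big)dx,
 \qquad F(u)=\tfrac{m^2}2|u|^2+G(u).
\]
The example to keep in mind is
\begin{equation}\label{eq:model}
 g(u)=\big(e^{|u|^{2k}}-1\big)u,\qquad k=1,2,3,\dots
\end{equation}

In dimensions $d\ge3$ the global theory of defocusing wave equations ends at
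the Sobolev exponent, up to logarithmic corrections \cite{Tao07}. For
supercritical powers, blow-up has been found for certain systems with $d=3$
\cite{Tao16}, and for complex and real fields in higher dimensions
\cite{SWZ24,CIP,SWZ26}. In the plane the borderline is set by the
Trudinger--Moser inequality. The Dirichlet integral controls $e^{|u|^2}$ and
nothing that grows substantially faster. Thus \eqref{eq:model} is critical for
$k=1$ and supercritical for $k\ge2$. In the latter case the Cauchy problem is
ill-posed in the energy space, by a result of Ibrahim, Majdoub and Masmoudi
\cite{IMM11}.

For critical growth, Nakamura and Ozawa \cite{NO} treated small data. Ibrahim,
Majdoub and Masmoudi \cite{IMM06} obtained global solutions of
\begin{equation}\label{eq:original}
 u_{tt}-\Delta u+ue^{u^2}=0
\end{equation}
for $E\le2\pi$. With Nakanishi \cite{IMMN} they proved scattering in the same
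range, once the cubic term is removed. Struwe \cite{Str11,Str13} showed that
smooth solutions of \eqref{eq:original} are global at every energy. With both
the mass and the cubic term removed, Sack \cite{Sack} proved scattering for
smooth, compactly supported radial data of any size, and Sack and Struwe
\cite{SS} dispensed with the symmetry. Their method, conformal inversion, does
not allow for a mass. All of these works rest on inequalities of
Trudinger--Moser type, and we know of no published large-data scattering
theorem for faster growth.

We show that the Trudinger--Moser inequality does not mark the limit of
scattering theory, with or without mass. Throughout we assume that
$G\in C^6(\RR^N)$ and
\begin{align}
 r\Phi'(r)&\ge(6-2m)\Phi(r)>0 &&\text{for } r>0,\label{eq:H1}\\
 \Phi'(r)&\le C_\eps e^{\eps r^2}\Phi(r) &&\text{for } r\ge1
 \text{ and every }\eps>0.\label{eq:H2}
\end{align}
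The first condition is the usual repulsivity assumption. The second restricts
only the \emph{logarithmic derivative} of $\Phi$. By \eqref{eq:H1} we have
$\Phi(r)\le\Phi(1)r^{6-2m}$ on $[0,1]$. Hence, by Taylor's formula, there is
$\kappa\ge0$ with
\begin{equation}\label{eq:taylor}
 g(u)=\kappa|u|^2u+O(|u|^5),\qquad Dg(u)=O(|u|^2)\qquad\text{for }|u|\le1,
\end{equation}
and $\kappa=0$ if $m=0$. We call a solution of \eqref{eq:main} with $g=0$ a
\emph{free} solution.

\begin{thm}\label{thm:main}
Assume \eqref{eq:H1} and \eqref{eq:H2}. For all data \eqref{eq:data}, equation
\eqref{eq:main} has a unique global solution with $u[\cdot]\in C(\RR;\HH^s)$.
\begin{enumerate}
\item[(i)] Let $m=0$. Then $\sup_{\RR\times\RR^2}|u|$ is bounded in terms of
$G$, $s$ and $\norm{u[0]}_{\HH^s}$. If in addition
\begin{equation}\label{eq:weight}
 \int_{\RR^2}|x|^2\big(|u_1|^2+|\nabla u_0|^2+G(u_0)\big)dx<\infty,
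\end{equation}
then there are free solutions $v_\pm$ such that
\[
 \norm{u[t]-v_\pm[t]}_{\dot H^1\times L^2}\to0\qquad\text{as }t\to\pm\infty .
\]
\item[(ii)] Let $m=1$, and suppose that $N=1$ or $\kappa=0$. Then $u$ is
bounded on $\RR\times\RR^2$, and there are free solutions $v_\pm$ such that
\[
 \norm{u[t]-v_\pm[t]}_{\HH^s}\to0\qquad\text{as }t\to\pm\infty .
\]
\end{enumerate}
\end{thm}

The theorem applies, for both values of $m$ and every $N$, to \eqref{eq:model}
with any $k\ge2$, to $G=|u|^6e^{|u|^p}$ with any $p>0$, and to
$G=|u|^6e^{\cosh|u|}$. Part (i) contains the scattering theorems of
\cite{Sack,SS}. Part (ii) needs no decay of the data, and it includes equation
\eqref{eq:original} itself, with its mass and its cubic term, at every energy.
By \cite{IMM11}, a well-posedness theory for these nonlinearities cannot reach
$s=1$. We do not treat growth beyond \eqref{eq:H2}, nor the massless equation
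with a cubic term. The restriction on $(N,\kappa)$ in (ii) arises only because
we quote a theorem of Killip, Stovall and Vi\c{s}an \cite{KSV} that is stated
for real fields.

We first reduce the theorem to bounds on $u$ and $g(u)$. The map
$u\mapsto g(u)$ is Lipschitz from bounded sets of $H^s$ to $H^1$, and
$\norm{g(u)}_{H^1}\le C(\norm{u}_{L^\infty})\norm{u}_{H^1}$. So there is a
unique local solution. It depends continuously on the data, has finite speed
of propagation, and can be continued for as long as it stays bounded. The
multiplier identities below are computed for smooth compactly supported data,
and the resulting inequalities extend to \eqref{eq:data} by approximation. By
time reversal we need only consider $t\ge0$.

Let $\JD=\sqrt{1-\Delta}$. For $2<q\le\infty$ and $\frac1q+\frac1r=\frac12$ we
have the Strichartz estimate (see, for instance, \cite{KSV})
\begin{equation}\label{eq:str}
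\begin{split}
 &\sup_t\norm{w[t]}_{\HH^1}+\norm{\JD^{2/r}w}_{L^q_tL^r_x}\\
 &\qquad\le C\norm{w[t_0]}_{\HH^1}
 +C\norm{\JD^{1/2}(w_{tt}-\Delta w+w)}_{L^{4/3}_{t,x}} .
\end{split}
\end{equation}

\begin{lemma}\label{lem:reduce}
Let $u$ be a solution on $[t_0,\infty)$. If $m=0$ and $g(u)\in L^1_tL^2_x$,
then $u$ scatters in $\dot H^1\times L^2$. If $m=1$ and
$g(u)\in L^{4/3}_tW^{1,4/3}_x$, then $u$ scatters in $\HH^s$, and
\[
 \sup_{t\ge t_0}\norm{u[t]}_{\HH^s}\le C\norm{u[t_0]}_{\HH^s}
 +C\norm{g(u)}_{L^{4/3}_tW^{1,4/3}_x}.
\]
\end{lemma}

\begin{proof}
Pull the Duhamel integral back to time $t_0$ by the free flow. For $m=0$ it
converges in $\dot H^1\times L^2$ as $t\to\infty$, by the energy inequality.
For $m=1$ it converges in $\HH^{3/2}$, with the stated bound, by
\eqref{eq:str} with half a derivative more.
\end{proof}

The main step is a pointwise bound that is uniform in time for $m=0$ and grows
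like $\sqrt{\log\log t}$ for $m=1$. As in the classical work of J\"orgens
\cite{Jor}, we insert the flux through light cones into Duhamel's formula. As
in \cite{Str13}, we compare $u$ with its local averages. Two observations take
the place of the Trudinger--Moser inequality. First, distant sources produce a
H\"older continuous wave whose H\"older constant involves only $\Phi'/\Phi$.
By the argument of Brezis and Gallouet \cite{BG}, only the logarithm of this
constant affects the amplitude. Second, where $|u|$ is close to its maximum,
all nearby sources point in almost the same direction. Since the fundamental
solution is positive there, they can only decrease $|u|$. Positivity was used
in a different way for supercritical equations in \cite{BS}.

Section \ref{sec:small} shows that a solution of the massive equation scatters
once its free continuation has small amplitude. Section \ref{sec:bound}
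establishes the pointwise bound, and with it global existence. In Section
\ref{sec:large} we deduce scattering. For $m=0$ we use the conformal energy.
For $m=1$ we use Nakanishi's Morawetz estimate \cite{Nak} to find one time at
which Section \ref{sec:small} applies, a strategy similar to that of Dodson
and Murphy \cite{DM}.

\section{Scattering for small amplitudes}\label{sec:small}

In this section $m=1$, and $N=1$ or $\kappa=0$. We write $v^{t_0}$ for the
free solution with $v^{t_0}[t_0]=u[t_0]$. Besides \eqref{eq:str} we use the
decay estimate \cite{MSW}
\begin{equation}\label{eq:disp}
 \norm{\JD^{-1}\sin(t\JD)f}_{L^4}\le C|t|^{-1/2}\norm{f}_{L^{4/3}} .
\end{equation}
We also need the following theorem of \cite{KSV}, whose proof relies on the
corresponding result of Dodson \cite{Dod} for the Schr\"odinger equation.
\emph{For $\kappa>0$, every real solution of
$w_{tt}-\Delta w+w+\kappa w^3=0$ with $\norm{w[t_0]}_{\HH^1}\le K$ is global
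and satisfies $\norm{w}_{L^4(\RR\times\RR^2)}\le S(\kappa,K)<\infty$.} For
$\kappa=0$ the same bound holds for every $N$, by \eqref{eq:str}.

\begin{lemma}\label{lem:small}
For every $E_1>0$ there are $\eta>0$ and $C$ with the following property. If a
solution has energy $E\le E_1$ and $|v^{t_0}|\le\eta$ on
$[t_0,\infty)\times\RR^2$, then it exists on $[t_0,\infty)$ and satisfies there
\[
 |u|\le1,\qquad\norm{g(u)}_{L^{4/3}_tW^{1,4/3}_x}\le C\sqrt E .
\]
\end{lemma}

\begin{proof}
Put $v=v^{t_0}$. Let $w$ solve $w_{tt}-\Delta w+w+\kappa|w|^2w=0$ with
$w[t_0]=u[t_0]$. Then $\norm{w}_{L^4_{t,x}}\le S$, where $S$ depends only on
$\kappa$ and $E_1$. Let $\eta<\delta\le1$, and suppose that on $I=[t_0,t_1]$
\begin{equation}\label{eq:boot1}
 \norm{u}_{L^\infty_{t,x}}\le\delta,\qquad\norm{u}_{L^4_{t,x}}\le S+1 .
\end{equation}
The constants below do not depend on $I$, $\delta$ or $\eta$.

We use a form of Gronwall's lemma. Let $2<q<\infty$, and let $0\le y\in L^q(I)$
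satisfy
\[
 y(t)\le y_0(t)+\int_{t_0}^t(t-t')^{-1/2}a(t')y(t')\,dt' .
\]
Then $\norm{y}_{L^q}\le C\norm{y_0}_{L^q}$, where $C$ depends only on $q$ and
on a bound for $\norm{a}_{L^2}$. To see this, divide $I$ into intervals on
which $\norm{a}_{L^2}$ is small and apply the Hardy--Littlewood--Sobolev
inequality on each in turn.

By \eqref{eq:taylor},
\[
 \norm{g(u)-\kappa|w|^2w}_{L^{4/3}}\le
 C(\norm{u}_{L^4}^2+\norm{w}_{L^4}^2)\norm{u-w}_{L^4}
 +C\delta^2\norm{u}_{L^4}^3 .
\]
So \eqref{eq:disp} and the choice $y=\norm{u-w}_{L^4}$, $q=4$ give
$\norm{u-w}_{L^4_{t,x}}\le C\delta^2$. We fix $\delta$ so that this is at most
$\frac12$, which improves the second bound in \eqref{eq:boot1}.

Next, $\norm{v(t)}_{L^4}\le C\eta^{1/2}$ and $\norm{v}_{L^4_{t,x}}\le C$.
Choosing $y=\norm{u}_{L^4}$ and $q=8$ we get
\[
 \norm{u}_{L^8_tL^4_x}\le C\norm{v}_{L^8_tL^4_x}\le C\eta^{1/4}.
\]
Since $t^{-1/2}$ lies in $L^{8/5}(0,1)$ and in $L^{8/3}(1,\infty)$, another
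use of \eqref{eq:disp} yields
\begin{equation}\label{eq:L4}
 \norm{u-v}_{L^\infty_tL^4_x}\le C\norm{u}_{L^8_tL^4_x}^3
 +C\norm{u}_{L^4_{t,x}}^2\norm{u}_{L^8_tL^4_x}\le C\eta^{1/4}.
\end{equation}

Finally let $X=\norm{u}_{L^{8/3}_tL^8_x}$. H\"older's inequality gives
\[
 \norm{g(u)}_{L^{4/3}_{t,x}}\le C,\qquad
 \norm{g(u)}_{L^{4/3}_tW^{1,4/3}_x}\le CX^2\sqrt E .
\]
By interpolation and \eqref{eq:str},
\[
 X\le C+C\norm{\JD^{1/4}g(u)}_{L^{4/3}_{t,x}}\le C+CX^{1/2}.
\]
Hence $X\le C$. This is the claimed bound for $g(u)$ on $I$, and it implies
$\norm{u-v}_{L^\infty_tH^{3/2}_x}\le C$. Now \eqref{eq:L4} and
$\norm{f}_{L^\infty}^2\le C\norm{f}_{L^4}\norm{f}_{H^{3/2}}$ show that
$|u|\le\eta+C\eta^{1/8}$. For small $\eta$ this is at most $\delta/2$. By
continuity, \eqref{eq:boot1} holds for all $t_1$.
\end{proof}

\section{Pointwise bounds for large data}\label{sec:bound}

Now $m$, $N$ and $\kappa$ are arbitrary, subject to \eqref{eq:H1} and
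\eqref{eq:H2}. Let $u$ be a solution on $[0,T]$. Constants $C$ depend only on
$G$, $s$ and a bound for $\norm{u[0]}_{\HH^s}$, and in particular not on $T$.
We set
\begin{gather*}
 M=\max\big\{1,\sup\nolimits_{[0,T]\times\RR^2}|u|\big\},\qquad
 A=2+\sup_{1\le r\le M}\frac{\Phi'(r)}{\Phi(r)},\\
 L=1+m\log(2+T),\qquad\Lambda=AL,\qquad\Gamma(H)=\sup_{0\le r\le H}\Phi'(r).
\end{gather*}
Since $\Phi$ is increasing and $(\log\Phi)'\le A$ on $[1,M]$,
\begin{equation}\label{eq:Gamma}
 \max\{1,\Gamma(H)\}\le CA\Phi(H)\le CAe^{AH}\qquad(1\le H\le M).
\end{equation}
For $|u|\le1$ we have
\begin{equation}\label{eq:smallu}
 |g(u)|\le CF(u)\quad\text{if }m=1,\qquad
 |g(u)|\le CG(u)^{5/6}\quad\text{if }m=0 .
\end{equation}
The first bound is clear. For the second, extend $\Phi$ by zero to the
negative axis. The extension is monotone and has a bounded sixth derivative on
$(-\infty,1]$. The Landau--Kolmogorov inequality on $(-\infty,r]$ then gives
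$\Phi'(r)\le C\Phi(r)^{5/6}$ for $r\le1$.

\subsection{Flux and fundamental solution}
Integrating the energy identity over a truncated backward light cone, we
obtain
\begin{equation}\label{eq:flux}
 \int_{\{y:\ 0\le t-|y|\le T\}}F\big(u(t-|y|,x-y)\big)\,dy\le E
\end{equation}
for every vertex $(t,x)$, including those with $t>T$. The fundamental solution
of the free equation is
\[
 W(\tau,y)=\frac{\cos(m\rho)}{2\pi\rho},\qquad\rho=\sqrt{\tau^2-|y|^2},
\]
for $|y|<\tau$, and it vanishes elsewhere. It is nonnegative for $\tau\le1$,
and $\int|W(\tau,y)|\,dy\le\tau$. With $\sigma=\tau-|y|>0$ we have
$\rho^2\ge\sigma\tau$, so that
\begin{equation}\label{eq:W}
 |W|\le(\sigma\tau)^{-1/2},\qquad
 |\nabla_yW|\le\sigma^{-3/2}\tau^{-1/2}+m\sigma^{-1}.
\end{equation}
As before, $v^{t_0}$ is the free solution with $v^{t_0}[t_0]=u[t_0]$. For
$0\le t_1\le t_0\le\min\{t,T\}$, Duhamel's formula reads
\begin{equation}\label{eq:duh}
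 v^{t_0}(t,x)=v^{t_1}(t,x)-\int_{t-t_0}^{t-t_1}\!\!\int_{\RR^2}
 W(\tau,y)\,g\big(u(t-\tau,x-y)\big)\,dy\,d\tau .
\end{equation}
Put $\gamma=\min\{s-1,\frac14\}$. Since $\norm{\nabla v^0(t)}_{H^{s-1}}\le C$,
\begin{equation}\label{eq:v0}
 |v^0(t,x+h)-v^0(t,x)|\le C|h|^\gamma\qquad(|h|\le1).
\end{equation}

\subsection{Distant sources}

\begin{lemma}\label{lem:far}
Let $0<|h|\le r\le1$ and $t\ge0$. If $t_0=0$ or $0<t_0\le\min\{T,t-r\}$, then
\[
 |v^{t_0}(t,x+h)-v^{t_0}(t,x)|\le C\Lambda(|h|/r)^{1/2}+C|h|^\gamma .
\]
\end{lemma}

\begin{proof}
Let $\varphi(\tau,y)=|g(u(t-\tau,x-y))|$ for $t-t_0<\tau<t$, and $\varphi=0$
otherwise. Thus $\varphi=0$ for $\tau<r$. By \eqref{eq:duh} and \eqref{eq:v0}
it suffices to prove
\begin{equation}\label{eq:fargoal}
 \iint|W(\tau,y+h)-W(\tau,y)|\,\varphi(\tau,y)\,dy\,d\tau
 \le C\Lambda(|h|/r)^{1/2}.
\end{equation}
We integrate first over the cones $\tau=\sigma+|y|$. For each $\sigma\ge0$ we
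claim that
\begin{equation}\label{eq:cone}
 \int\frac{\varphi(\sigma+|y|,y)}{(\sigma+|y|)^{1/2}}\,dy\le CAr^{-1/2}.
\end{equation}
If $m=1$, then $|g(u)|\le CAF(u)$ everywhere. So \eqref{eq:flux} and
conservation of energy give
\begin{equation}\label{eq:cone1}
 \int\varphi(\sigma+|y|,y)\,dy\le CA,\qquad\iint\varphi\,dy\,d\tau\le CAT,
\end{equation}
and \eqref{eq:cone} follows. If $m=0$, the same argument handles the set where
$|u|\ge1$. On the remaining set, \eqref{eq:smallu}, \eqref{eq:flux} and
H\"older's inequality bound the integral by
\[
 CE^{5/6}\Big(\int_{\sigma+|y|\ge r}(\sigma+|y|)^{-3}dy\Big)^{1/6}\le Cr^{-1/6}.
\]
This proves \eqref{eq:cone}.

In the region $\tau-|y|\le2|h|$ we estimate the two kernels in
\eqref{eq:fargoal} separately. By \eqref{eq:W} and \eqref{eq:cone}, applied
with the base points $x$ and $x+h$, each contributes at most
\[
 CAr^{-1/2}\int_0^{3|h|}\sigma^{-1/2}d\sigma\le CA(|h|/r)^{1/2}.
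\]
In the region $\sigma=\tau-|y|>2|h|$ the mean value theorem bounds the
difference of the kernels by $C|h|(\sigma^{-3/2}\tau^{-1/2}+m\sigma^{-1})$. By
\eqref{eq:cone}, the first term contributes at most $CA(|h|/r)^{1/2}$. The
second is present only for $m=1$. We use the first bound in \eqref{eq:cone1}
for $\sigma\le2+T$ and the second for $\sigma>2+T$. The result is at most
\[
 CA|h|\Big(\log\frac{2+T}{|h|}+1\Big)\le CAL|h|^{1/2}. \qedhere
\]
\end{proof}

We record a crude consequence, in which all sources are taken into account.

\begin{lemma}\label{lem:holder}
For $0\le t_0\le T$, $t\ge t_0$ and $|h|\le1$,
\[
 |v^{t_0}(t,x+h)-v^{t_0}(t,x)|\le C\big(\Lambda+\Gamma(M)\big)|h|^\gamma .
\]
\end{lemma}

\begin{proof}
Take $r=|h|^{1/2}$ and $t_1=\max\{0,\min\{t_0,t-r\}\}$. By \eqref{eq:duh} we
have $|v^{t_0}-v^{t_1}|\le r^2\Gamma(M)$ at time $t$. Now apply Lemma
\ref{lem:far} to $v^{t_1}$.
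\end{proof}

\subsection{Comparison with averages}
For $z=(t,x)$ let $\overline w_r(z)$ be the mean of $w(t,\cdot)$ over the disc
$B_r(x)$. If $\norm{\nabla_{t,x}w(t)}_{L^2}^2\le2E$ for all $t$, then
\begin{align}
 |\overline w_r(z)-\overline w_r(z')|&\le C
 &&(|t-t'|\le r,\ |x-x'|\le r),\label{eq:av1}\\
 |\overline w_r(z)-\overline w_{r'}(z)|&\le C\sqrt{1+\log(r/r')}
 &&(0<r'\le r).\label{eq:av2}
\end{align}
Indeed, $|\nabla_{t,x}\overline w_r|\le C/r$. The difference in \eqref{eq:av2}
is the integral of $\nabla w(t,x+y)$ against a kernel that is supported in
$|y|\le r$ and bounded by $C/\max\{|y|,r'\}$, so the Cauchy--Schwarz
inequality applies. Both estimates hold for $u$ and for every $v^{t_0}$.

For $z=(t,x)\in[0,T]\times\RR^2$ and $0\le r\le1$ consider the truncated cone
\[
 K_r(z)=\{z'=(t',x'):\ \max\{0,t-r\}\le t'\le t,\ |x-x'|\le t-t'\}
\]
and the integrals
\[
 \Pi_r(z)=\int_{K_r(z)}W(z-z')\,g(u(z'))\,dz',\qquad
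 \Pi^*_r(z)=\int_{K_r(z)}W(z-z')\,|g(u(z'))|\,dz' .
\]
Here $W\ge0$, so $|\Pi_r|\le\Pi_r^*$. To a level $H\in[1,M]$ we attach the
radius $r(H)=\min\{1,\Gamma(H)^{-1/2}\}$. It is chosen so that
\begin{equation}\label{eq:negl}
 \Pi_r^*(z)\le1\quad\text{if }r\le r(H)\text{ and }|u|\le H
 \text{ a.e.\ in }K_r(z).
\end{equation}

\begin{lemma}\label{lem:B}
There is a number $B$ with $1\le B\le C\sqrt{\log\Lambda}$ such that for all
$z\in[0,T]\times\RR^2$, $0<r\le1$ and $1\le H\le M$,
\begin{align}
 |u(z)+\Pi_r(z)-\overline u_r(z)|&\le B,\label{eq:B1}\\
 |\overline u_r(z')-\overline u_r(z)|&\le B\qquad(z'\in K_r(z)),\label{eq:B2}\\
 |\overline u_{r(H)}(z)|&\le H+B.\label{eq:B3}
\end{align}
\end{lemma}

\begin{proof}
Since $\Lambda\ge2$, any constant is bounded by $C\sqrt{\log\Lambda}$. So
\eqref{eq:B2} follows from \eqref{eq:av1}.

For \eqref{eq:B1} let $t_0=\max\{0,t-r\}$ and $v=v^{t_0}$. By \eqref{eq:duh}
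we have $u(z)+\Pi_r(z)=v(z)$. Put $r'=r\Lambda^{-2}$. Lemma \ref{lem:far}
gives $|v(z)-\overline v_{r'}(z)|\le C$, and \eqref{eq:av2} gives
$|\overline v_{r'}(z)-\overline v_r(z)|\le C\sqrt{\log\Lambda}$. Finally $u$
and $v$ agree at time $t_0$, so $|\overline v_r(z)-\overline u_r(z)|\le C$ by
\eqref{eq:av1}.

For \eqref{eq:B3} let $r_1=C_1A^{1/2}r(H)$. By \eqref{eq:Gamma} we can choose
the constant $C_1\ge1$ so that $\pi r_1^2\Phi(H)\ge2E$. As $\int G(u)\,dx\le E$,
we have $|u(t,\cdot)|\le H$ on at least half of $B_{r_1}(x)$. Poincar\'e's
inequality then gives $|\overline u_{r_1}(z)|\le H+C$. Now use \eqref{eq:av2}
to pass from $r_1$ to $r(H)$.
\end{proof}

\subsection{The direction of the nearby sources}

\begin{prop}\label{prop:max}
We have $M\le130B$.
\end{prop}

\begin{proof}
Suppose that $M>130B$. Put $H=M-3B$ and $r_0=r(H)$, and call a point $z$
\emph{high} if $|u(z)|\ge H$. The function
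\[
 \omega(t_1)=\sup\big\{|u(z)-\overline u_r(z)|:\
 z\in[0,t_1]\times\RR^2,\ 0<r\le r_0\big\}
\]
is continuous, because $u\in C([0,T];L^\infty)$. By \eqref{eq:B1},
$\omega(0)\le B$. We assume that $\omega(t_1)\le20B$ and show that
$\omega(t_1)\le17B$. Fix $z\in[0,t_1]\times\RR^2$ and $0<r\le r_0$.

If $K_r(z)$ contains no high point, then \eqref{eq:negl} and \eqref{eq:B1}
give $|u(z)-\overline u_r(z)|\le2B$. So suppose that it contains one. We
proceed in three steps.

\textit{i) The sources are aligned.} By our assumption and \eqref{eq:B2},
\[
 |u(z')-u(z)|\le41B\qquad\text{for all }z'\in K_r(z).
\]
In particular $|u(z)|\ge H-41B\ge82B$. Hence each $u(z')$ makes an angle of at
most $\pi/6$ with $\nu=u(z)/|u(z)|$. Since $g(u)$ is a positive multiple of
$u$, we have $\nu\cdot g(u(z'))\ge\frac12|g(u(z'))|$ throughout $K_r(z)$. We
take the component of \eqref{eq:B1} along $\nu$ and use $W\ge0$ to obtain
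\begin{equation}\label{eq:key}
 |u(z)|+\tfrac12\Pi_r^*(z)\le|\overline u_r(z)|+B .
\end{equation}
This holds for every $z\in[0,t_1]\times\RR^2$ and $0<r\le r_0$ such that
$K_r(z)$ contains a high point.

\textit{ii) The vertex is almost high.} We claim that $|u(z)|\ge M-7B$. Let
$r'\in[0,r]$ be the least number such that $K_{r'}(z)$ contains a high point
$z'$. If $r'=0$, then $z$ is high and we are done. Otherwise we apply
\eqref{eq:key} at $z'$ with radius $r'$, which is allowed because $z'$ is
itself high. This gives $|\overline u_{r'}(z')|\ge H-B$, and therefore
$|\overline u_{r'}(z)|\ge H-2B$ by \eqref{eq:B2}. By minimality, all high
points of $K_{r'}(z)$ lie in its base. So $\Pi^*_{r'}(z)\le1$ by
\eqref{eq:negl}, and \eqref{eq:B1} yields $|u(z)|\ge H-4B=M-7B$.

\textit{iii) The sources are small.} Insert this lower bound and
$|\overline u_r(z)|\le M$ into \eqref{eq:key}. We find $\Pi_r^*(z)\le16B$, and
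so $|u(z)-\overline u_r(z)|\le17B$ by \eqref{eq:B1}.

Thus $\omega(t_1)\le17B$, and by continuity $\omega(T)\le17B$. Consequently
\eqref{eq:key} holds with $r=r_0$ at every high point $z\in[0,T]\times\RR^2$.
With \eqref{eq:B3} it gives $|u(z)|\le H+2B=M-B$. At all other points
$|u|<H$. Hence $\sup|u|\le M-B$, which contradicts the definition of $M$.
\end{proof}

Proposition \ref{prop:max} says that $M^2\le C\log A+C\log L$. By
\eqref{eq:H2}, $\log A\le\eps M^2+C_\eps$ for every $\eps>0$. Absorbing this
term, we conclude that
\begin{equation}\label{eq:bound}
 M^2\le C(1+\log L),\qquad A\le C_\theta L^\theta\quad\text{for every }\theta>0 .
\end{equation}
So $u$ is bounded on bounded time intervals and therefore global. If $m=0$,
then $L=1$ and the bound is independent of $T$. This proves the existence
statement of Theorem \ref{thm:main} and the first assertion of part (i).

\section{Scattering for large data}\label{sec:large}

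\subsection{The massless case}
Let $m=0$ and assume \eqref{eq:weight}. We use the classical conformal
identity, as in \cite{GP}. Multiply \eqref{eq:main} by
$(t^2+|x|^2)u_t+2t\,x\cdot\nabla u+tu$ and integrate. The quantity
\[
\begin{split}
 \mathcal E(t)=\int_{\RR^2}\Big(&\tfrac12|tu_t+x\cdot\nabla u+u|^2
 +\tfrac12|t\nabla u+xu_t|^2\\
 &+\tfrac12|x\wedge\nabla u|^2+(t^2+|x|^2)G(u)\Big)dx
\end{split}
\]
then satisfies $\mathcal E'(t)=t\int(6G(u)-u\cdot g(u))\,dx$. This is
nonpositive by \eqref{eq:H1}. As $\mathcal E(0)<\infty$, we get
\begin{equation}\label{eq:pot}
 \int_{\RR^2}G(u(t,x))\,dx\le Ct^{-2},
\end{equation}
where the constants now also depend on the integral in \eqref{eq:weight}.

By \eqref{eq:bound} and Lemma \ref{lem:holder} with $t_0=t$, the functions
$u(t,\cdot)$ and $G(u(t,\cdot))$ are bounded in $C^\gamma$, uniformly in $t$.
If $G(u(t,x))=\delta$, then $G(u(t,\cdot))\ge\delta/2$ on a disc of radius
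$c\delta^{1/\gamma}$. Hence \eqref{eq:pot} implies
$\norm{G(u(t))}_{L^\infty}\le Ct^{-\beta}$ with $\beta=2\gamma/(\gamma+2)$.
Since $u$ is bounded, \eqref{eq:smallu} gives $|g(u)|\le CG(u)^{5/6}$
everywhere. Therefore
\[
 \norm{g(u(t))}_{L^2}^2\le C\norm{G(u(t))}_{L^\infty}^{2/3}
 \int_{\RR^2}G(u)\,dx\le Ct^{-2-2\beta/3}.
\]
So $g(u)\in L^1([1,\infty);L^2)$, and Lemma \ref{lem:reduce} completes the
proof of part (i).

\subsection{Two estimates for the massive case}
From now on $m=1$, and $N=1$ or $\kappa=0$. The first estimate is due to
Nakanishi \cite{Nak}. We recall the proof to show that the growth of $G$ plays
no role.

\begin{lemma}\label{lem:mor}
We have
\[
 \int_1^\infty\!\!\int_{\RR^2}
 \frac{|t\nabla u+xu_t|^2+t^2\,u\cdot g(u)}{(t+|x|)^3}\,dx\,dt\le CE .
\]
\end{lemma}

\begin{proof}
We raise indices $i,j\in\{0,1,2\}$ with the metric
$\mathsf m=\operatorname{diag}(-1,1,1)$. The tensor
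$Q_{ij}=\partial_iu\cdot\partial_ju
-\mathsf m_{ij}(\frac12\partial^lu\cdot\partial_lu+F(u))$ is divergence free.
Let $d=(t^2+|x|^2)^{1/2}$ and $q=\frac12\partial^i\partial_id=t^2/d^3$. The
current
\[
 Y_i=Q_{ij}\partial^jd+q\,u\cdot\partial_iu-\tfrac12|u|^2\partial_iq
\]
satisfies
\[
 \partial^iY_i=\frac{|t\nabla u+xu_t|^2+|x\wedge\nabla u|^2}{d^3}
 +q\big(u\cdot g(u)-2G(u)\big)-\tfrac12|u|^2\partial^i\partial_iq .
\]
For $t\ge1$ we have $\int|Y_0|\,dx\le CE$ and
$|\partial^i\partial_iq|\le Ct^{-3}$. Moreover $\int|u|^2dx\le2E$, and
$u\cdot g-2G\ge\frac12u\cdot g$ by \eqref{eq:H1}. It remains to integrate in
space and time.
\end{proof}

The second estimate is a simple form of the localised decay estimate in
\cite{IMMN}. Let $P_\mu$, $\mu=1,2,4,\dots$, be radial Littlewood--Paley
projections, with $P_1$ covering the low frequencies.

\begin{lemma}\label{lem:loc}
For $t\ge1$ and $0<\ell\le t/4$ we have, uniformly in $\mu$,
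\[
 \norm{\JD^{-1}e^{-it\JD}P_\mu f}_{L^\infty}\le
 C(\ell/t)^{1/2}\norm{f}_{L^2}+C\ell^{-1}\norm{xf}_{L^2}.
\]
\end{lemma}

\begin{proof}
The convolution kernel $\mathsf k$ of the operator is radial, and
$\norm{\mathsf k}_{L^2}\le C$. This takes care of the part of $f$ outside
$B_\ell(0)$. For the other part we need
$\norm{\mathsf k}_{L^2(B_\ell(x))}\le C(\ell/t)^{1/2}$ for all $x$. If
$|x|\ge t/2$, this holds because $B_\ell(x)$ has at least $ct/\ell$ disjoint
images under rotations about the origin. If $|x|<t/2$, it follows from the
bound $|\mathsf k(y)|\le C/t$ for $|y|\le3t/4$. For $\mu\le2$ this bound is
the usual dispersive estimate. For $\mu\ge4$ the phase
$y\cdot\xi-t\langle\xi\rangle$ has gradient of size at least $t/8$ on the
support of the multiplier, and one integration by parts gives the bound.
\end{proof}

\subsection{Choice of a good time}
Let $T$ be large, and put
\[
 \eps=(\log T)^{-1},\qquad\lambda=2^{\lceil\eps^{-1/20}\rceil},\qquad
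 P=\sum_{\mu\le\lambda}P_\mu .
\]
The interval $[\sqrt T,T]$ contains at least $c\log T$ disjoint intervals of
the form $[R,2R]$. By Lemma \ref{lem:mor}, one of them satisfies
\begin{equation}\label{eq:R}
 \frac1R\int_R^{2R}\!\!\int_{|x|\le8R}
 \Big(R^{-2}|t\nabla u+xu_t|^2+u\cdot g(u)\Big)dx\,dt\le C\eps .
\end{equation}
Note that $R^{-1}\le C\eps$. Fix $\chi\in C_c^\infty(B_8(0))$ with
$0\le\chi\le1$ and $\chi=1$ on $B_4(0)$, and write $\chi_R=\chi(\cdot/R)$.

\begin{lemma}\label{lem:good}
There is a time $t_*\in[R,2R]$ such that the free solution $v^{\rm in}$ with
$v^{\rm in}[t_*]=\chi_Ru[t_*]$ satisfies
\[
 \norm{Pv^{\rm in}(t)}_{L^\infty}\le C\eps^{1/80}\qquad\text{for all }t\ge t_* .
\]
\end{lemma}

\begin{proof}
Let $w=\chi_Ru$. Then $w_{tt}-\Delta w+w=-n$, where
\[
 n=\chi_Rg(u)+n',\qquad n'=2\nabla\chi_R\cdot\nabla u+(\Delta\chi_R)u,\qquad
 \norm{n'}_{L^2}\le C/R .
\]
Where $|u|\ge\eps^{1/2}$ we have $|g(u)|\le\eps^{-1/2}u\cdot g(u)$. Elsewhere
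$|g(u)|\le C\eps^{1/2}|u|^2$. So \eqref{eq:R} gives
\begin{equation}\label{eq:gL1}
 \frac1R\int_R^{2R}\norm{\chi_Rg(u)}_{L^1}\,dt\le C\eps^{1/2}.
\end{equation}

Working componentwise, set $\phi=\JD w+iw_t$, so that $\phi_t+i\JD\phi=-in$.
The operator
\[
 J=e^{-it\JD}\,x\,e^{it\JD}=x+it\nabla\JD^{-1}
\]
commutes with $\partial_t+i\JD$. We have $J\phi=a+ib$ with the real functions
\[
 a=x\JD w-t\nabla\JD^{-1}w_t,\qquad b=t\nabla w+xw_t ,
\]
and these satisfy
\begin{equation}\label{eq:ab}
 a_t-\JD b=t\nabla\JD^{-1}n,\qquad b_t+\JD a=-xn .
\end{equation}
For $t\in[R,2R]$ the energy gives $\norm{a}_{L^2}+\norm{b}_{L^2}\le CR$, since
$x\JD w=\JD(xw)+\nabla\JD^{-1}w$. Also
$b=\chi_R(t\nabla u+xu_t)+tu\nabla\chi_R$, so by \eqref{eq:R}
\begin{equation}\label{eq:b}
 \frac1R\int_R^{2R}\norm{b}_{L^2}^2\,dt\le CR^2\eps .
\end{equation}

We transfer this smallness from $b$ to $Pa$. The operator $\JD^{-1}P$ maps
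$L^1$ to $L^2$ with norm at most $C\sqrt{\log\lambda}\le C\eps^{-1/40}$. Hence
\eqref{eq:ab} yields
\[
 \frac d{dt}\langle Pb,\JD^{-1}Pa\rangle\le
 -\norm{Pa}_{L^2}^2+\norm{Pb}_{L^2}^2
 +CR^2\eps^{-1/40}\norm{\chi_Rg(u)}_{L^1}+CR .
\]
The inner product on the left is $O(R^2)$. We average over $[R,2R]$ and use
\eqref{eq:gL1} and \eqref{eq:b}. This produces a time $t_*\in[R,2R]$ with
\[
 \norm{PJ\phi(t_*)}_{L^2}^2\le CR^2\eps^{19/40}.
\]

Let $f=e^{it_*\JD}P\phi(t_*)$. The commutator $[J,P]=[x,P]$ is bounded on
$L^2$, uniformly in $\lambda$. Therefore
\[
 \norm{f}_{L^2}\le C,\qquad
 \norm{xf}_{L^2}=\norm{JP\phi(t_*)}_{L^2}\le CR\eps^{19/80}.
\]
Moreover $Pv^{\rm in}(t)=\operatorname{Re}\JD^{-1}e^{-it\JD}f$, and $f$ has at
most $C\eps^{-1/20}$ nonzero Littlewood--Paley pieces. We apply Lemma
\ref{lem:loc} to each of them with $\ell=\eps^{1/8}R$. For $t\ge t_*$ this gives
\[
 \norm{Pv^{\rm in}(t)}_{L^\infty}\le
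 C\eps^{-1/20}\big(\eps^{1/16}+\eps^{9/80}\big)\le C\eps^{1/80}. \qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
With $t_*\le T$ from Lemma \ref{lem:good}, we decompose the free continuation
of $u$ as
\[
 v^{t_*}=Pv^{\rm in}+Pv^{\rm ex}+(1-P)v^{t_*},
\]
where $v^{\rm ex}$ is the free solution with
$v^{\rm ex}[t_*]=(1-\chi_R)u[t_*]$. We show that each term tends to zero
uniformly on $[t_*,\infty)\times\RR^2$ as $T\to\infty$. For the first term
this is Lemma \ref{lem:good}.

For the second, let $\tilde u$ be the solution of \eqref{eq:main} with
$\tilde u[0]=(1-\chi_{R/4})u[0]$. As $T\to\infty$ we have $R\to\infty$, so
these data tend to zero in $\HH^s$. Their energy and the supremum of their
free evolution then tend to zero as well. By Lemmas \ref{lem:small} and
\ref{lem:reduce}, $\sup_{t\ge0}\norm{\tilde u[t]}_{\HH^s}\to0$. Finite speed
of propagation gives $u=\tilde u$ for $|x|\ge2R+t$. At time $t_*$ this region
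contains the support of $1-\chi_R$. Hence
\[
 \sup_t\norm{Pv^{\rm ex}(t)}_{L^\infty}\le C\norm{\tilde u[t_*]}_{\HH^s}\to0 .
\]

For the third term we use Section \ref{sec:bound} on the interval $[0,T]$.
The operator $P$ is convolution with a Schwartz function of integral one at
scale $\lambda^{-1}$. So Lemma \ref{lem:holder} gives
\[
 \sup_{t\ge t_*}\norm{(1-P)v^{t_*}(t)}_{L^\infty}\le
 C\lambda^{-\gamma}\big(\Lambda+\Gamma(M)\big).
\]
By \eqref{eq:Gamma} and \eqref{eq:bound},
\[
 \log\big(\Lambda+\Gamma(M)\big)\le CAM+\log L\le C(\log T)^{1/40},
\]
whereas $\log\lambda\ge(\log2)(\log T)^{1/20}$. Thus the third term also tends
to zero.

Now fix $T$ so large that $|v^{t_*}|\le\eta$ on $[t_*,\infty)\times\RR^2$,
where $\eta$ is the constant of Lemma \ref{lem:small} for $E_1=E+1$. That
lemma shows that $|u|\le1$ for $t\ge t_*$ and that
$g(u)\in L^{4/3}([t_*,\infty);W^{1,4/3})$. On $[0,t_*]$ the solution is
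bounded by \eqref{eq:bound}. Lemma \ref{lem:reduce} now gives part (ii), and
Theorem \ref{thm:main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BS} M.~Beceanu and A.~Soffer, \emph{A positivity criterion for the
wave equation and global existence of large solutions}, arXiv:1605.07713.

\bibitem{BG} H.~Brezis and T.~Gallouet, \emph{Nonlinear Schr\"odinger
evolution equations}, Nonlinear Anal. \textbf{4} (1980), 677--681.

\bibitem{CIP} M.~Cadiot, A.~D.~Ionescu and S.~Palasek, \emph{Finite-time
blow-up for the real-valued defocusing energy-supercritical NLW},
arXiv:2610.06678.

\bibitem{Dod} B.~Dodson, \emph{Global well-posedness and scattering for the
defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke
Math. J. \textbf{165} (2016), 3435--3516.

\bibitem{DM} B.~Dodson and J.~Murphy, \emph{A new proof of scattering below
the ground state for the 3D radial focusing cubic NLS}, Proc. Amer. Math. Soc.
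\textbf{145} (2017), 4859--4867.

\bibitem{GP} R.~Glassey and H.~Pecher, \emph{Time decay for nonlinear wave
equations in two space dimensions}, Manuscripta Math. \textbf{38} (1982),
387--400.

\bibitem{IMM06} S.~Ibrahim, M.~Majdoub and N.~Masmoudi, \emph{Global solutions
for a semilinear, two-dimensional Klein--Gordon equation with exponential-type
nonlinearity}, Comm. Pure Appl. Math. \textbf{59} (2006), 1639--1658.

\bibitem{IMM11} S.~Ibrahim, M.~Majdoub and N.~Masmoudi, \emph{Well- and
ill-posedness issues for energy supercritical waves}, Anal. PDE \textbf{4}
(2011), 341--367.

\bibitem{IMMN} S.~Ibrahim, M.~Majdoub, N.~Masmoudi and K.~Nakanishi,
\emph{Scattering for the two-dimensional energy-critical wave equation}, Duke
Math. J. \textbf{150} (2009), 287--329.

\bibitem{Jor} K.~J\"orgens, \emph{Das Anfangswertproblem im Gro{\ss}en f\"ur
eine Klasse nichtlinearer Wellengleichungen}, Math. Z. \textbf{77} (1961),
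295--308.

\bibitem{KSV} R.~Killip, B.~Stovall and M.~Vi\c{s}an, \emph{Scattering for the
cubic Klein--Gordon equation in two space dimensions}, Trans. Amer. Math. Soc.
\textbf{364} (2012), 1571--1631.

\bibitem{MSW} B.~Marshall, W.~Strauss and S.~Wainger, \emph{$L^p$--$L^q$
estimates for the Klein--Gordon equation}, J. Math. Pures Appl. \textbf{59}
(1980), 417--440.

\bibitem{NO} M.~Nakamura and T.~Ozawa, \emph{Global solutions in the critical
Sobolev space for the wave equations with nonlinearity of exponential growth},
Math. Z. \textbf{231} (1999), 479--487.

\bibitem{Nak} K.~Nakanishi, \emph{Energy scattering for nonlinear
Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2},
J. Funct. Anal. \textbf{169} (1999), 201--225.

\bibitem{Sack} M.~Sack, \emph{Scattering for a massless critical nonlinear
wave equation in two space dimensions}, Anal. PDE \textbf{7} (2014), no.~3;
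arXiv:1307.2462.

\bibitem{SS} M.~Sack and M.~Struwe, \emph{Scattering for a critical nonlinear
wave equation in two space dimensions}, Math. Ann. \textbf{365} (2016),
969--985.

\bibitem{SWZ24} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the
supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.

\bibitem{SWZ26} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the
supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{Str11} M.~Struwe, \emph{Global well-posedness of the Cauchy problem
for a super-critical nonlinear wave equation in two space dimensions}, Math.
Ann. \textbf{350} (2011), 707--719.

\bibitem{Str13} M.~Struwe, \emph{The critical nonlinear wave equation in two
space dimensions}, J. Eur. Math. Soc. \textbf{15} (2013), 1805--1823.

\bibitem{Tao07} T.~Tao, \emph{Global regularity for a logarithmically
supercritical defocusing nonlinear wave equation for spherically symmetric
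data}, J. Hyperbolic Differ. Equ. \textbf{4} (2007), 259--265.

\bibitem{Tao16} T.~Tao, \emph{Finite-time blowup for a supercritical
defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\end{thebibliography}

\end{document}
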